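# Rigid Nilpotent Orbits and Their Unitary Representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible unitary representations of $O(p,q)$, $Sp_{2n}(\mathbb R)$ and $Mp_{2n}(\mathbb R)$ attached to an arbitrary rigid nilpotent orbit. They are parametrized by an explicit set of finite-dimensional unitary representations of the reductive centralizer. The main tool is a positivity theorem, valid for all real semisimple groups, which transfers unitarity to the finite W-algebra.

## Introduction

For a real semisimple group $G$ and a complex nilpotent orbit $\mathcal O$, let $\Pi_u(\mathcal O)$ be the set of irreducible unitary representations $\pi$ with $\mathcal V(\mathrm{Ann}\,\pi)=\overline{\mathcal O}$. The basic case for the orbit method is that of a *rigid* orbit, one not induced from a proper Levi subalgebra. For orthogonal and symplectic groups, the main theorem of He [He] shows that $\Pi_u(\mathcal O)$ is nonempty when $\mathcal O$ is special, rigid and has a real point. Our goal is to determine the whole set $\Pi_u(\mathcal O)$, for every rigid orbit of these groups.

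### 0.1 Unipotent representations and exhaustion

The existence of unipotent representations is now well understood. Barbasch, Ma, Sun and Zhu [BMSZ] constructed all special unipotent representations of real classical groups and proved them unitary. See [AIMV] and [Yu] for general groups. Losev and Yu [LY] classified Harish-Chandra modules over the unipotent ideals of [LMM] for orbits with small boundary, and Davis and Mason-Brown [DM] proved that these modules are unitary.

In these works the annihilator is prescribed. We ask the converse question: which annihilators and which modules does unitarity allow? Answers were known for representations of low rank ([Li], [HL]) and for complex classical groups [B]. In general there are conjectures, notably [He, Conjecture 6] and [DM, §1.2].

### 0.2 Main results

Let $G$ be $O(p,q)$ with $p+q\ge3$, $Sp_{2n}(\mathbb R)$ or $Mp_{2n}(\mathbb R)$. **For $Mp_{2n}(\mathbb R)$ all representations are assumed genuine.**

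Let $\mathbf d$ be a Young diagram with $r_i$ rows of length $i$ and with columns $m_1\ge\dots\ge m_\ell>0$. Call an index $i\le \ell$ *orthogonal* if $i$ is odd and $G=O(p,q)$, or if $i$ is even and $G$ is one of the other two groups. Call the remaining indices *symplectic*. The orbit $\mathcal O_{\mathbf d}$ is rigid exactly when $r_i>0$ for all $i\le\ell$ and $r_i\neq2$ for all orthogonal $i$ [CM, Thm. 7.3.5].

A real form of $\mathcal O_{\mathbf d}$ is given by a signed diagram $\mathbf D$. Its reductive centralizer in the linear group is
$$\prod_{i\text{ orthogonal}}O(p_i,q_i)\times\prod_{i\text{ symplectic}}Sp_{r_i}(\mathbb R),\qquad p_i+q_i=r_i .$$
Call an orthogonal index *definite* if $p_iq_i=0$. Let $\Pi_u(\mathbf D)$ be the set of irreducible unitary representations whose Harish-Chandra module has as associated variety the closure of the $K$-orbit with diagram $\mathbf D$.

The *parity condition* is:

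**(P)** all $m_i$ are even ($G=Sp_{2n}(\mathbb R)$); all $m_i$ are odd ($G=Mp_{2n}(\mathbb R)$); all $m_i$ have the same parity ($G=O(p,q)$).

Under (P), $r_i$ is even for $i<\ell$. Let $\Sigma(\mathbf D)$ be the set of families $\sigma=(\sigma_i)$, indexed by the orthogonal $i$, where $\sigma_i$ is a representation of $O(p_i,q_i)$ of the following kind.

- If $i$ is not definite, $\sigma_i$ is one of the four characters.
- If $i<\ell$ is definite, $\sigma_i$ is $1$, $\det$, or the irreducible representation of highest weight $(k_i,k_i,\dots,k_i)$ for an integer $k_i\geq1$.
- If $i=\ell$ is definite, $\sigma_i$ is any irreducible representation.

Put $k_i=0$ when $\sigma_i$ is a character.

**Theorem 1.** *Let $\mathcal O_{\mathbf d}$ be rigid. Then $\Pi_u(\mathcal O_{\mathbf d})$ is the disjoint union of the sets $\Pi_u(\mathbf D)$. It is empty if (P) fails. If (P) holds, then for every $\mathbf D$:*

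1. *The isotropy representation, twisted by a fixed character, defines a bijection $\Pi_u(\mathbf D)\to\Sigma(\mathbf D)$.*
2. *Every $\pi\in\Pi_u(\mathbf D)$ is a summand of a module cohomologically induced in the weakly fair range. The inducing module is a unitary character of a product of groups $U(a,b)$ (or their double covers), tensored with a special unipotent representation attached to a rigid orbit.*
3. *The infinitesimal character of the representation with parameter $\sigma$ consists of the following segments:*
   - *$(k_i+\frac{m_i}2-1,\ k_i+\frac{m_i}2-2,\ \dots,\ k_i-\frac{m_{i+1}}2)$ for each orthogonal $i<\ell$;*
   - *the highest weight of $\sigma_\ell$ plus $\rho(\mathfrak o(m_\ell))$, if $\ell$ is orthogonal;*
   - *the positive terms of $(\frac{m_1}2,\frac{m_1}2-1,\dots)$, if $G\neq O(p,q)$.*

**Corollary.** *Assume (P). Then $\Pi_u(\mathbf D)$ is finite if and only if no definite index has $r_i>1$. In that case all its members are special unipotent.*

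Theorem 1 rests on a result about all groups and all orbits. A nilpotent $e\in\mathfrak p$ has a finite W-algebra $\mathcal W$, which contains the real reductive centralizer $\mathfrak r_0$. An ideal $I\subset U(\mathfrak g)$ determines an ideal $I_\dagger\subset\mathcal W$. These notions are reviewed in Chapter 1.

**Theorem 2.** *Let $G$ be connected semisimple with finite center. Let $\pi\in\Pi_u(\mathcal O)$, $I=\mathrm{Ann}\,\pi$ and $e\in AV(\pi)\cap\mathcal O$. Then the finite-dimensional algebra $\mathcal W/I_\dagger$ has a nonzero finite-dimensional module with an inner product for which $\mathfrak r_0$ acts by skew-Hermitian operators.*

**Theorem 3.** *Let $G$ be connected semisimple with finite center, let $\mathcal O$ be rigid and let $e\in\mathcal O\cap\mathfrak p$. Suppose that $\mathfrak r_0$ has no compact simple ideal, as is always the case for complex $G$. Then only finitely many $\pi\in\Pi_u(\mathcal O)$ have $e\in AV(\pi)$. If moreover $\mathfrak g_e=[\mathfrak g_e,\mathfrak g_e]$, the annihilator of each is the unipotent ideal of $\mathcal O$.*

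**Remarks.**

1. The condition $\mathfrak g_e=[\mathfrak g_e,\mathfrak g_e]$ holds for all rigid orbits of simple Lie algebras except six, all of exceptional type ([Ya], [dG]).
2. Conjecture 6 of [He] predicts that the representations constructed there are exhaustive unless the *last* index is definite with $r_\ell\geq2$. The Corollary shows that definite indices $i<\ell$ must be excluded as well. The simplest examples are classical: they come from unitary highest weight modules of $\mathfrak o(2,2s+2)$, $s\ge2$, with orbit $[2^2,1^{2s}]$ [EHW].
3. The action of the centralizer on generalized Whittaker models was used to restrict wave front sets by Mœglin [M] and by Gomez, Gourevitch and Sahi [GGS]. Theorem 2 supplies an archimedean restriction that comes from unitarity. Its proof uses wave packets [CF], in the spirit of the localized vectors of Nelson and Venkatesh [NV].

## Chapter 1. Invariants

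### 1.1 Notation

Let $\mathfrak g_0=\mathfrak k_0\oplus\mathfrak p_0$ be the Lie algebra of $G$, with Cartan involution $\theta$ and complexification $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Let $K_0$ be the maximal compact subgroup and $K$ its complexification. We identify $\mathfrak g^*$ with $\mathfrak g$ by a positive multiple $(\ ,\ )$ of the Killing form. Put
$$y^*=-\bar y,\qquad y^\sharp=-\theta\bar y,\qquad |y|^2=(y,y^\sharp).$$

A *Kostant–Sekiguchi triple* is an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e\in\mathfrak p$ and $f=\bar e$. Each nilpotent $K$-orbit in $\mathfrak p$ is represented by such a triple, unique up to $K_0$ [S]. We always represent orbits in this way.

Let $\mathfrak g(j)$ be the $j$-eigenspace of $\mathrm{ad}\,h$. Let $\mathfrak r$, $\mathfrak r_0$, $K_R$ be the centralizers of the triple in $\mathfrak g$, $\mathfrak g_0$, $K$. Let $R$ be its centralizer in the complex adjoint group, or in the full complex isometry group in the classical case. Let $2\gamma_e\in\mathfrak k_R^*$ be the differential of the character of $K_R$ on $\bigwedge^{\rm top}(\mathfrak k/\mathfrak k_e)^*$.

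### 1.2 Associated variety and isotropy representation

For a Harish-Chandra module $M$, let $AV(M)\subset\mathfrak p$ be the support of $\mathrm{gr}\,M$. Suppose $AV(M)\subset\overline{Ke}$. Filter $\mathrm{gr}\,M$ by the powers of the ideal of $\overline{Ke}$ and add up the fibers of the quotients at $e$. This gives a representation $\mathrm{Iso}_e(M)$ of $K_R$, additive in exact sequences [V2, Thm. 2.13].

If $M$ is irreducible and $\mathcal V(\mathrm{Ann}\,M)=\overline{\mathcal O}$, then $AV(M)$ lies in $\overline{\mathcal O}$ and meets $\mathcal O$. If the boundary of $\mathcal O$ has codimension at least $4$, then $AV(M)$ is the closure of a single $K$-orbit [V2, Thms. 4.6, 8.4]. Rigid classical orbits satisfy this condition (see [LY, §1.2]). This gives the disjoint union in Theorem 1.

### 1.3 Finite W-algebras

We use four known facts. The first three hold for any $\mathfrak{sl}_2$-triple in $\mathfrak g$.

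**(W1) Decomposition** ([L1], [L3, §2]). Let
$$U_\hbar=T(\mathfrak g)[\hbar]/(xy-yx-\hbar^2[x,y]),\qquad \deg\hbar=1,\quad \deg\mathfrak g(j)=j+2 .$$
Let $\mathfrak m$ be the ideal generated by $\hbar$ and all $y-(e,y)$, and let $\widehat U_\hbar$ be the $\mathfrak m$-adic completion. Put $V=[\mathfrak g,f]$. There is a graded $R$-equivariant map $\iota:V\to\widehat U_\hbar$ with
$$\iota(u)\equiv u-(e,u)\bmod\mathfrak m^2,\qquad[\iota u,\iota v]=\hbar^2(e,[u,v]).$$
The algebra $\widehat U_\hbar$ is the completed tensor product of the Weyl algebra generated by $\iota(V)$ and its commutant. The homogeneous elements of the commutant span the Rees algebra of a filtered algebra $\mathcal W$.

For an ideal $I\subset U(\mathfrak g)$, the closure of its Rees ideal $I_\hbar$ is the completed tensor product of the Weyl algebra and the Rees ideal of an ideal $I_\dagger\subset\mathcal W$. The embedding $\mathfrak r\subset\mathcal W$ is $x\mapsto x-x_V$, where $x_V$ is the symmetrized quadratic expression in $\iota(V)$ that acts on $V$ as $x$ does. Up to isomorphism, none of this depends on $\iota$.

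**(W2) Generators** ([P], [GG]). As a Poisson algebra, $\mathrm{gr}\,\mathcal W=\mathbb C[e+\mathfrak g_f]=S(\mathfrak g_e)$, with $\mathfrak g_e(j)$ in degree $j+2$. The symplectic leaves of the slice $e+\mathfrak g_f$ are the components of its intersections with adjoint orbits. Choose a filtered $R$-equivariant lift $\Theta:\mathfrak g_e\to\mathcal W$ extending the embedding of $\mathfrak r$. For $x\in\mathfrak g_e(a)$ and $y\in\mathfrak g_e(b)$, the element $[\Theta x,\Theta y]-\Theta[x,y]$ is a polynomial in the $\Theta(\mathfrak g_e(j))$ with $j<a+b$.

**(W3) Primitive ideals** [L2, §1.2]. Let $\mathcal O$ be the orbit of $e$. If $I$ is primitive with $\mathcal V(I)=\overline{\mathcal O}$, then $I_\dagger$ has finite codimension, and the irreducible $\mathcal W/I_\dagger$-modules form one $R$-orbit. This orbit determines $I$.

**(W4) Harish-Chandra modules** ([L3, §6.1], [LY, §5]). There is an exact functor $M\mapsto M_\dagger$ from Harish-Chandra modules with $AV(M)\subset\overline{Ke}$ to finite-dimensional $K_R$-equivariant $\mathcal W$-modules. It has the following properties.

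- As a $K_R$-module, $M_\dagger\cong\mathrm{Iso}_e(M)$.
- The differential of the $K_R$-action is the action of $\mathfrak k_R\subset\mathcal W$ plus $\gamma_e$.
- If $IM=0$, then $I_\dagger M_\dagger=0$.
- If the boundary of $Ke$ has codimension at least $2$, the functor is fully faithful modulo the modules supported on that boundary.

In the last case, for irreducible $M,M'$ with associated variety $\overline{Ke}$,
$$\mathrm{Hom}_{\mathfrak g,K}(M,M')=\mathrm{Hom}_{\mathcal W,K_R}(M_\dagger,M'_\dagger).\tag{1}$$

The references take $K$ connected. For $O(p,q)$, let $K^\circ$ be the identity component, and let $M^1$ be the sum of the irreducible $(\mathfrak g,K^\circ)$-summands of $M$ with associated variety $\overline{K^\circ e}$. Then $M$ is induced from the $(\mathfrak g,K^\circ K_R)$-module $M^1$, and $M_\dagger=M^1_\dagger$. So (1) follows from the connected case by taking $K_R$-invariants.

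## Chapter 2. Nilpotent Orbits

In this chapter $G$ is one of our three classical groups. We assume $r_i>0$ for all $i\le \ell$, but not rigidity.

### 2.1 Centralizers and the parity condition

Let $E$ be the standard module of $\mathfrak g$ and $N=\dim E$. It has a grading $E=E^+\oplus E^-$ for which $\mathfrak k$ is even and $\mathfrak p$ is odd. Write $E=\bigoplus_i S_i\otimes E_i$, where $S_i$ is the irreducible $\mathfrak{sl}_2$-module of dimension $i$.

We identify $E_i$ with the space of highest weight vectors in $S_i\otimes E_i$. It is graded, and it carries an orthogonal or symplectic form according to the type of $i$. The group $R$ is the product of the isometry groups of the $E_i$, and
$$K_R=\prod_{i\text{ orthogonal}}O(E_i^+)\times O(E_i^-)\ \times\prod_{i\text{ symplectic}}GL(E_i^+).$$
Here $\dim E_i^\pm=p_i,q_i$ for orthogonal $i$. For $Mp_{2n}(\mathbb R)$, $K_R$ is the double cover of this group defined by $\det_{E^+}^{1/2}$. A *sign character* is a character of the component group of the displayed product.

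**Lemma 2.1.** *If (P) holds, $K_R$ has a character $\chi_0$ with differential $\gamma_e$. If (P) fails, $K_R$ has no nonzero representation on which the Lie algebras of all the $GL$ factors act by $\gamma_e$. (For $Mp_{2n}(\mathbb R)$, both statements refer to genuine representations.)*

*Proof.* The form $\gamma_e$ vanishes on the orthogonal factors. Fix a symplectic $i$ and let $T=\{\mathrm{diag}(z,1,\dots,1)\}\subset GL(E_i^+)$.

The space $\mathfrak k/\mathfrak k_e$ is a $T$-stable Lagrangian in $\mathfrak g/\mathfrak g_e$. So the weight $2\gamma_e|_T$ is congruent modulo $2$ to the sum of the positive weights of $T$ on $\mathfrak g/\mathfrak g_e$. For $j\ne i$, the module $E_i\otimes E_j$ occurs there $ij-\min(i,j)$ times. The modules $S^2E_i$ and $\bigwedge^2E_i$ contribute even numbers. Hence
$$2\gamma_e|_T\equiv\sum_{j\text{ orthogonal}}\min(i,j)\,r_j\equiv\begin{cases}m_{i+1}&\text{if }\mathfrak g\text{ is symplectic},\\ m_1-m_i&\text{if }\mathfrak g\text{ is orthogonal}.\end{cases}$$

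For the linear groups we need all these weights to be even. For $Mp_{2n}(\mathbb R)$ we need them all odd, since $T$ has weight $\pm1$ on $\det E^+$. As $m_i\equiv m_{i+1}$ for symplectic $i$, this is condition (P). $\square$

We fix one such $\chi_0$.

### 2.2 Deleting columns

Assume (P), and let $i$ be definite with $r_i\ge2$. Put $s=r_i/2$ if $i<\ell$, and $s=1$ if $i=\ell$. Let $Y$ be the variety of isotropic $s$-planes $\Lambda\subset E_i$. Put $E_{>i}=\bigoplus_{j>i}E_j$. For $\Lambda\in Y$, the subspace
$$F_\Lambda=\Lambda\oplus E_{>i}\subset\ker e$$
is isotropic. It is graded because $i$ is definite.

Fix $\Lambda$. Let $E'=F_\Lambda^\perp/F_\Lambda$, and let $e'$ be the operator induced by $e$ on $E'$. Primes will denote objects attached to $(E',e')$. The diagram of $e'$ is obtained by deleting the columns $m_i,m_{i+1}$ if $i<\ell$, and by replacing $m_\ell$ with $m_\ell-2$ if $i=\ell$. We call this a *step at $i$*. It preserves (P) and the distinctness of the column lengths.

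The stabilizer of $\Lambda$ in $K_R$ has a Levi factor $D$, obtained from $K_R$ by replacing $O(E_i)$ with $GL(\Lambda)\times O(\Lambda^\perp/\Lambda)$. The action on $E'$ maps $D$ to $K'_R$. This map identifies the orthogonal factors of the two groups and sends $GL$ factors into $GL$ factors.

Let $\mathfrak q=\mathfrak l\oplus\mathfrak v$ be the $\theta$-stable parabolic subalgebra stabilizing $F_\Lambda$. Let $\mathfrak u$ be the opposite nilradical and $Q_K$ the stabilizer of $F_\Lambda$ in $K$. Consider the proper map
$$\mu:\ \mathcal Z=K\times_{Q_K}\big(\overline{K'e'}+\mathfrak v\cap\mathfrak p\big)\longrightarrow\mathfrak p .$$
A point of $\mathcal Z$ is a pair $(F,z)$ with $F\in K\cdot F_\Lambda$, $z\in\mathfrak p$ and $zF=0$, such that $z$ induces an element of $\overline{K'e'}$ on $F^\perp/F$.

**Lemma 2.2.** *We have $\mu^{-1}(e)=\{(F_\Lambda,e):\Lambda\in Y\}$ and $\mu(\mathcal Z)=\overline{Ke}$.*

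*Proof.* On $E_i\oplus E_{>i}=\ker e\cap\mathrm{im}\,e^{i-1}$ consider the form $\beta(e^{i-1}x,y)=(x,y)$. Its radical is $E_{>i}$, and it induces the form on $E_i$.

Let $(F,e)\in\mathcal Z$ and $F_0=F\cap\mathrm{im}\,e^{i-1}$. The space $e^{i-1}F^\perp$ has dimension $\mathrm{rk}\,e^{i-1}-\dim F_0$. It meets $F$ in the radical of $\beta|_{F_0}$. So the rank of $e^{i-1}$ on $F^\perp/F$ is
$$\mathrm{rk}\,e^{i-1}-2\dim F_0+\mathrm{rk}(\beta|_{F_0}).$$
This cannot exceed its value for $F_\Lambda$, which is $\mathrm{rk}\,e^{i-1}-2\dim F$. Therefore $F=F_0$, and the image of $F$ in $E_i$ is isotropic. Comparing dimensions shows that $F$ is one of the spaces $F_\Lambda$. All of these occur, since $O(E_i)$ is transitive on $Y$.

Next, $\dim\mathfrak g_e=\frac12\sum_j m_j(m_j\mp1)$, with the minus sign for orthogonal $j$. Also $\dim\mathcal Z=\dim\mathfrak u+\dim K'e'$. Hence
$$\dim\mathcal Z-\dim Ke=\tfrac12\big(\dim\mathfrak g_e-\dim\mathfrak g'_{e'}-(\dim F_\Lambda)^2\big).$$
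The right side is $s(s-1)/2$ if $i<\ell$ and $r_\ell-2$ if $i=\ell$. In both cases it equals $\dim Y$. So $\mu^{-1}(Ke)$ has the dimension of $\mathcal Z$. It is dense, because $K$ permutes the components of $\mathcal Z$ transitively. $\square$

## Chapter 3. A Positivity Theorem

In this chapter we prove Theorem 2. We may assume $e\ne0$. Let $M$ be the Harish-Chandra module of $\pi$, and put
$$H=-h,\qquad \eta=2H/|H|^2 .$$
The plan is to find vectors in $\pi$ that concentrate at the point $f-e-h\in i\mathfrak g_0$, and then to evaluate the W-algebra of that point on them.

### 3.1 Two lemmas on the moment map

The first lemma is a case of an inequality of Ness [N].

**Lemma 3.1.** *For $0\ne z\in\overline{\mathcal O}$ we have $|[z,z^\sharp]|\ge2|z|^2/|h|$. If equality holds, then $[z,z^\sharp]=(2|z|^2/|h|^2)\,h'$ with $[h',z]=2z$.*

*Proof.* The compact form of the adjoint group sweeps out $\overline{\mathcal O}$ from $\bigoplus_{j\ge2}\mathfrak g(j)$. So there is $h'=h'^\sharp$ with $|h'|=|h|$ such that $z=\sum_{j\ge2}z_j$ and $[h',z_j]=jz_j$. Then $([z,z^\sharp],h')=\sum j|z_j|^2\ge2|z|^2$. Apply the Cauchy–Schwarz inequality. $\square$

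Let $\mathfrak p_j$ be the $j$-eigenspace of $\mathrm{ad}\,H$ in $\mathfrak p$.

**Lemma 3.2.** *Let $\xi\in i\mathfrak g_0\cap\overline{\mathcal O}$. Suppose $(\xi-H,y)=0$ for all $y\in\mathfrak k+\sum_{j\le-3}\mathfrak p_j$. Then $\xi$ is $K_0$-conjugate to $f-e-h$.*

*Proof.* Write $\xi=H+P$ with $P=\sum P_j\in i\mathfrak p_0$. Then $P_j=0$ for $j\ge3$. Since $P^\sharp=-P$, the same holds for $j\le-3$.

From $(\xi,\xi)=0$ we get $|P|=|H|$, so $|\xi|^2=2|H|^2$. As $[\xi,\xi^\sharp]=-2[H,P]$, Lemma 3.1 gives $|[H,P]|\ge2|P|$. Hence equality holds, and $P=P_2+P_{-2}$.

The element $h'$ of Lemma 3.1 is then $P_{-2}-P_2$. The $\mathfrak k$-component of $[h',\xi]=2\xi$ reads $[P_{-2},P_2]=H$. Thus $(-P_{-2},h,P_2)$ is a Kostant–Sekiguchi triple. It has the same neutral element as $(e,h,f)$, so the two are conjugate under $K$ [KR], and therefore under $K_0$. $\square$

### 3.2 Extremal $K$-types

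Choose positive roots for $\mathfrak k$ that make $H$ dominant, and let $\mathfrak n$ be the sum of their root spaces. Fix a $K$-stable good filtration $F_m$ of $M$, and put $M_m=F_m\ominus F_{m-1}\cong\mathrm{gr}_mM$. By unitarity,
$$\mathfrak p\,M_m\subset M_{m-1}\oplus M_m\oplus M_{m+1}.\tag{2}$$
Let $\Gamma$ be the set of pairs $(\lambda,m)$ such that $M_m$ contains the $K$-type of highest weight $\lambda$.

**Lemma 3.3.** *There is a constant $C$ with $|\lambda|\ge m|\eta|-C$ on $\Gamma$. There is a sequence $(\lambda_n,m_n)\in\Gamma$ with $m_n\to\infty$ and $\lambda_n-m_n\eta$ bounded.*

*Proof.* We use Mumford's theorem ([N, Appendix], [Br]). Let $X\subset\mathfrak p$ be a closed irreducible $K$-stable cone. Consider the quotients $\lambda/k$, where $k>0$ and $\lambda$ is a highest weight in $\mathbb C[X]_k$. They are exactly the rational dominant values of $[z^\sharp,z]/|z|^2$ on $X\setminus0$.

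By Lemma 3.1, every highest weight in $\mathbb C[AV(M)]_k$ therefore has $|\lambda|\ge k|\eta|$. The module $(\mathrm{gr}\,M)^{\mathfrak n}$ is finitely generated over the finitely generated algebra $S(\mathfrak p)^{\mathfrak n}$. It thus has a finite filtration by shifted quotients of $\mathbb C[AV(M)]^{\mathfrak n}$. The first assertion follows.

The value of $[z^\sharp,z]/|z|^2$ at $e$ is $\eta$. So for some $k>0$ there is $\varphi\in S^k(\mathfrak p)^{\mathfrak n}$ of weight $k\eta$ that does not vanish identically on $Ke$. The localization $(\mathrm{gr}\,M)_\varphi$ is nonzero, so it has nonzero $\mathfrak n$-invariants. Hence some homogeneous highest weight vector $u\in\mathrm{gr}\,M$ has $\varphi^nu\ne0$ for all $n$. These vectors give the sequence. $\square$

**Lemma 3.4.** *There are unit vectors $v_n\in M$ and positive numbers $t_n\to0$ such that $\|t_n\pi(y)v_n\|=O(1)$ for all $y\in\mathfrak g$, and*
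$$\|(t_n\pi(y)-(H,y))v_n\|=O(t_n^{1/2})\qquad\Big(y\in\mathfrak k+\sum_{j\le-3}\mathfrak p_j\Big).\tag{3}$$

*Proof.* Along a sequence as in Lemma 3.3, the numbers $(\lambda_n,H)-2m_n$ are bounded. They lie in a coset of $\mathbb Z$ depending only on $M$, so they are constant along a subsequence. Since $|\lambda_n|=(\lambda_n,H)/|H|+O(1/m_n)$, the constant is at least $-C|H|$. Choose a sequence for which it is as small as possible.

Let $v=v_n\in M_{m_n}$ be a unit highest weight vector of weight $\lambda=\lambda_n$. Put $m=m_n$ and $t_n=|H|^2/2m$.

The $K$-types in $\mathfrak p\cdot U(\mathfrak k)v$ have highest weights $\lambda+\beta$, with $\beta$ a weight of $\mathfrak p$. By (2) and minimality, for large $n$ only those with $(\beta,H)\ge-2$ occur.

Let $\Omega_K=\sum x_a^2$, with $x_a$ an orthonormal basis of $i\mathfrak k_0$, and let $c(\lambda)$ be its eigenvalue on $v$. The Casimir of $\mathfrak g$ acts by a scalar. So $\|yv'\|=O(m)\|v'\|$ for $y\in\mathfrak g$ and $v'\in U(\mathfrak k)v$, which gives the first assertion. A negative root vector of $\mathfrak k$ sends $v$ to a vector of norm $O(m^{1/2})$. Hence
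$$\|(x-m(\eta,x))v\|=O(m^{1/2})\qquad(x\in\mathfrak k),$$
which is (3) for $y\in\mathfrak k$.

Now let $y\in\mathfrak p_j$ with $j\le-3$. The identity
$$\Omega_Ky=y\,\Omega_K+2\sum[x_a,y]x_a+\sum[x_a,[x_a,y]]$$
and the two estimates above give
$$\big\|\big(\Omega_K-c(\lambda)-4mj/|H|^2\big)yv\big\|=O(m^{3/2}).$$
On the $K$-type $\lambda+\beta$, the operator in parentheses equals $4m((\beta,H)-j)/|H|^2+O(1)$. On the $K$-types occurring in $yv$ we have $(\beta,H)-j\ge1$. Therefore $\|yv\|=O(m^{1/2})$, which proves (3). $\square$

### 3.3 Wave packets

**Definition.** Let $\xi_n$ be a bounded sequence in $i\mathfrak g_0$. Smooth unit vectors $w_n$ *concentrate at $\xi_n$* if there are $\delta\in(0,\frac12]$ and $\kappa\geq 0$ such that, for every $k$ and all $y_1,\dots,y_k\in\mathfrak g$,
$$\Big\|\prod_{a=1}^k\big(t_n\pi(y_a)-(\xi_n,y_a)\big)w_n\Big\|=O(t_n^{\delta k-\kappa}).\tag{4}$$

This property is preserved if we translate $w_n$ and $\xi_n$ by a bounded sequence in $G$. It is also preserved if we change $\xi_n$ by $O(t_n^\epsilon)$ with $\epsilon>0$.

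**Lemma 3.5.** *If $w_n$ concentrates at $\xi_n$ and $p\in\mathrm{gr}\,I$ is homogeneous, then $p(\xi_n)=O(t_n^{\delta/2})$.*

*Proof.* Let $u\in I$ have symbol $p$ and degree $d$. Expand $0=t_n^d\pi(u)=p(\xi_n)+b_n$. Here $b_n$ is a combination, with bounded coefficients, of nonempty monomials in $t_n$ and the operators $t_n\pi(y)-(\xi_n,y)$. Thus $|p(\xi_n)|^k=\|b_n^kw_n\|=O(t_n^{\delta k-\kappa})$ for all $k$. $\square$

**Theorem 3.6.** *Along a subsequence, there are vectors concentrating at the constant sequence $\xi=f-e-h$.*

*Proof.* Write $t=t_n$, $v=v_n$ and $d=\dim\mathfrak g$. For $\psi\in C_c^\infty(\mathfrak g_0)$ and $\zeta\in i\mathfrak g_0$, put
$$W(\psi,\zeta)=\int_{\mathfrak g_0}\psi(x)\,e^{-(\zeta,x)/\sqrt t}\,\pi(\exp\sqrt t\,x)v\,dx .$$

*Choice of $\xi_n$.* Fix $\phi$ with $\|\phi\|_2=1$, and put $\Phi(x)=\phi(x)\pi(\exp\sqrt t\,x)v$. By Plancherel's theorem,
$$d\nu=c\,t^{-d/2}\|W(\phi,\zeta)\|^2d\zeta$$
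is a probability measure, for a constant $c$ independent of $n$. Multiplication by $(\zeta,y)$ corresponds to the operator $\sqrt t\,\partial_y$ on $\Phi$. By the first assertion of Lemma 3.4,
$$\sqrt t\,\partial_y\Phi(x)=\phi(x)\,\pi(\exp\sqrt t\,x)\,t\pi(y)v+O(\sqrt t),$$
with the error supported in $\mathrm{supp}\,\phi$. Hence $\int|\zeta|^2d\nu=O(1)$, and $\int|(\zeta-H,y)|^2d\nu=O(t)$ for $y$ as in (3). By Chebyshev's inequality there is a bounded sequence $\xi_n$ such that
$$(\xi_n-H,y)\to0\ \text{ for these }y,\qquad\|W(\phi,\xi_n)\|\ge c'\,t^{d/4}.$$

*Concentration.* Put $R_y(X)=\frac{\mathrm{ad}X}{e^{\mathrm{ad}X}-1}\,y$ for small $X$. Then $\pi(y)\pi(\exp X)v$ is the derivative of $\pi(\exp X)v$ in the direction $R_y(X)$. Integration by parts gives
$$(t\pi(y)-(\zeta,y))\,W(\psi,\zeta)=\sqrt t\;W(\psi',\zeta),$$
$$\psi'=-\mathrm{div}\big(\psi\,R_y(\sqrt t\,x)\big)+t^{-1/2}\big(\zeta,R_y(\sqrt t\,x)-y\big)\psi .$$
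The map $\psi\mapsto\psi'$ does not enlarge supports. It is continuous for the $C^\infty$ topology, uniformly for small $t$ and bounded $\zeta$. Iterating, we see that the normalized vectors $W(\phi,\xi_n)$ satisfy (4) with $\delta=\frac12$ and $\kappa=d/4$.

*Moving to $\xi$.* Pass to a subsequence on which $\xi_n$ converges. By Lemma 3.5 the limit lies in $\overline{\mathcal O}$. By Lemma 3.2 we may assume, after translating by $K_0$, that the limit is $\xi$.

The element $\xi$ belongs to the triple $(\xi,-e-f,\xi^\sharp/4)$. Let $S=\xi+\mathfrak g_{\xi^\sharp}$ be its Slodowy slice. Since $S\cap i\mathfrak g_0$ is transversal to $G\xi$ in $i\mathfrak g_0$, we may translate by $g_n\to1$ and assume $\xi_n\in S$.

Now $S\cap\overline{\mathcal O}=\{\xi\}$. By the Nullstellensatz, each affine function on $S$ vanishing at $\xi$ has a power in $(\mathrm{gr}\,I)|_S$. Lemma 3.5 then gives $\xi_n-\xi=O(t_n^\epsilon)$ for some $\epsilon>0$. $\square$

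### 3.4 Proof of Theorem 2

The triples of $\xi$ and of $e$ span the same $\mathfrak{sl}_2$. They are therefore conjugate by an inner automorphism centralizing $\mathfrak r$. So we may form $\mathfrak m$, $V$, $\mathcal W$ and $I_\dagger$ at $\xi$ instead of $e$.

*The involution.* Extend $y\mapsto y^*$ to an antilinear anti-involution of $U_\hbar$ fixing $\hbar$. Since $\xi,\xi^\sharp\in i\mathfrak g_0$ and $e+f\in\mathfrak g_0$, it preserves $\mathfrak m$, $V$ and the grading. It preserves $I_\hbar$ because $\pi$ is unitary.

We can choose $\iota$ in (W1) to commute with $*$. Indeed, $\iota$ is built by successive approximation from $u\mapsto u-(\xi,u)$, which commutes with $*$. Suppose the commutation relations hold modulo $\hbar^2\mathfrak m^k$, $k\ge1$. The graded equivariant corrections $b:V\to\mathfrak m^{k+1}$ that make them hold modulo $\hbar^2\mathfrak m^{k+1}$ are the solutions of an inhomogeneous linear system. This system is solvable by the formal Poincaré lemma. If $b$ is a solution, so is $u\mapsto b(u^*)^*$, and we take the average of the two.

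With this choice, $*$ acts on $\mathcal W$ and on $\mathcal A=\mathcal W/I_\dagger$, and $x^*=-x$ for $x\in\mathfrak r_0\subset\mathcal W$. View $\mathcal W$ as the degree zero part of its Rees algebra with $\hbar$ inverted. This gives a $*$-homomorphism $a\mapsto\hat a$ from $\mathcal W$ to $\widehat U_\hbar[\hbar^{-1}]$.

*A positive functional.* Choose $a_1=1,a_2,\dots,a_r\in\mathcal W_{\le d}$ giving a basis of $\mathcal A$. Write $a_i^*a_j=\sum_l c_{ij}^la_l$ in $\mathcal A$. Let $w_n,\delta,\kappa$ be given by Theorem 3.6, and fix $k$ with $\delta k>\kappa+d$. Choose $b_i\in\hbar^{-d}U_\hbar$, with $b_1=1$, such that $\hbar^d(b_i-\hat a_i)$ lies in the closure of $\mathfrak m^k$. By (W1),
$$b_i^*b_j-\sum_lc_{ij}^lb_l\in\hbar^{-2d}(I_\hbar+\mathfrak m^k).\tag{5}$$

Let $\pi_n$ be the $*$-representation of $U_\hbar[\hbar^{-1}]$ on smooth vectors given by $y\mapsto t_n\pi(y)$ and $\hbar\mapsto t_n^{1/2}$. It kills $I_\hbar$. By (4), $\|\pi_n(b)w_n\|=O(t_n^{\delta k-\kappa})$ for $b\in\mathfrak m^k$.

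Define a linear form on $\mathcal A$ by $L_n(a_i)=\langle\pi_n(b_i)w_n,w_n\rangle$. Then $L_n(1)=1$, and (5) gives
$$L_n(a_i^*a_j)=\langle\pi_n(b_j)w_n,\pi_n(b_i)w_n\rangle+o(1).$$
The norms $\|L_n\|$ are bounded below. So any limit point $L$ of $L_n/\|L_n\|$ is nonzero and satisfies $L(a^*a)\ge0$ for all $a\in\mathcal A$.

The form $L(b^*a)$ on $\mathcal A$ is therefore nonzero and positive semidefinite. Its radical is a left ideal, and the quotient by it is the required module. $\square$

## Chapter 4. An Exhaustion Theorem

In 4.1 and 4.2, $G$ is one of our classical groups and $e$ is rigid.

### 4.1 A quotient of the W-algebra

Let $\mathfrak s\subset\mathfrak r$ be the sum of the symplectic factors, and let $J\subset\mathcal W$ be the ideal it generates. We have $\mathfrak g_e(1)=\bigoplus_iE_i\otimes E_{i+1}$. In each summand one factor is symplectic, so $\mathfrak g_e(1)=[\mathfrak s,\mathfrak g_e(1)]$. By equivariance,
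$$\Theta(\mathfrak g_e(1))\subset J.\tag{6}$$

The next argument is modeled on the study of abelian quotients in [PT].

**Lemma 4.1.** *The algebra $\mathcal W/J$ is generated by $\mathfrak r$.*

*Proof.* By Yakimova's theorem [Ya], $\mathfrak g_e(j)=[\mathfrak g_e(1),\mathfrak g_e(j-1)]$ for $j\ge1$. By (6) and (W2), modulo $J$ each element of $\Theta(\mathfrak g_e(j))$ is a polynomial in generators of smaller weight. Use induction on $j$. $\square$

The following lemma explains the rectangular highest weights in Theorem 1. It was suggested by the shifted Yangian relations in type A [BK].

**Lemma 4.2.** *Let $i<\ell$ be orthogonal, with $r_i=2s\ge4$. Every irreducible $\mathfrak o(E_i)$-submodule of a finite-dimensional $\mathcal W/J$-module has a highest weight of the form $(k,\dots,k,\pm k)$.*

*Proof.* We first compute some Poisson brackets on the slice, using the trace form. Consider the points
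$$e+A+z,\qquad A\in\mathfrak o(E_i),\quad z=f|_{S_i}\otimes C,\quad C\in\mathrm{End}(E_i)\text{ symmetric}.$$
Let $x,y\in\mathfrak g_e(1)$. At such a point, $\{x,y\}=([e+A+z,\tilde x],y)$, where $\tilde x\in x+[f,\mathfrak g]$ is determined by $[e+A+z,\tilde x]\in\mathfrak g_f$. Comparing weights gives $\tilde x=x-[f,[A,x]]+(\text{terms of weight}\le-3)$. Thus
$$\{x,y\}=\big([z,x]-[A,[A,[f,x]]],\ y\big).$$

Let $j=i\pm1$, with $j\geq1$. There are maps $\phi:S_j\to S_i$ and $\psi:S_i\to S_j$ of weight one, commuting with $e$, such that $\phi\psi=e$ and $\psi\phi=e$. Take $x$ with block $\phi\otimes X$ and $y$ with block $\psi\otimes X'$, where $X\in\mathrm{Hom}(E_j,E_i)$ and $X'\in\mathrm{Hom}(E_i,E_j)$ are arbitrary. With $b_i=\mathrm{tr}_{S_i}(fe)=(i^3-i)/6$, we find
$$\{x,y\}=2\,\mathrm{tr}\big((b_iC+(b_j-b_i)A^2)XX'\big).\tag{7}$$

Let $\mathrm{res}$ send an element of $\mathcal W_{\le4}$ to its symbol of degree $4$, restricted to the points above. By (6), the functions (7) lie in $\mathrm{res}(J\cap\mathcal W_{\le4})$. If $i>1$, subtract the cases $j=i+1$ and $j=i-1$. If $i=1$, use $b_1=0$. In either case $\mathrm{res}(J\cap\mathcal W_{\le4})$ contains $\mathrm{tr}(TA^2)$ for every $T$ in the space $S_0^2E_i$ of traceless symmetric matrices.

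As an $R$-module,
$$\mathcal W_{\le4}\cong\mathbb C\oplus\mathfrak r\oplus\mathfrak g_e(1)\oplus\mathfrak g_e(2)\oplus S^2\mathfrak r .$$
The module $S_0^2E_i$ occurs once in $S^2\mathfrak r$, once in $\mathfrak g_e(2)$ if $i>1$, and nowhere else. These copies restrict to nonzero multiples of $\mathrm{tr}(TA^2)$ and $\mathrm{tr}(TC)$. So the $R$-map $\mathrm{res}$ is injective on this isotypic component.

Since $J$ is $R$-stable, it follows that $\mathrm{tr}(T\mathbf A^2)\in J$ for all $T\in S^2_0E_i$. Here $\mathbf A$ is the matrix of standard generators of $\mathfrak o(E_i)\subset\mathcal W$.

The skew part of $\mathbf A^2$ is a multiple of $\mathbf A$, and its trace is a multiple of the Casimir. So for an irreducible submodule $V_\lambda$, the operator $\mathbf A$ on $E_i\otimes V_\lambda$ satisfies a quadratic equation. Up to a common affine change, its eigenvalue on the summand of highest weight $\lambda\pm\epsilon_a$ is $\pm(\lambda_a+s-a)$.

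Conjugating by $O(E_i)$, assume $\lambda_s\ge0$. If $\lambda_a>\lambda_{a+1}$ for some $a<s$, then $\lambda+\epsilon_1$, $\lambda+\epsilon_{a+1}$ and $\lambda-\epsilon_a$ all occur. They give three distinct eigenvalues, which is impossible. $\square$

### 4.2 Injectivity

**Theorem 4.3.** *If $\Pi_u(\mathbf D)$ is nonempty, then (P) holds, and $\pi\mapsto\mathrm{Iso}_e(\pi)\otimes\chi_0^{-1}$ is an injection of $\Pi_u(\mathbf D)$ into $\Sigma(\mathbf D)$.*

*Proof.* Let $\mathfrak r_{nc}\supset\mathfrak s$ be the sum of the symplectic factors and the indefinite orthogonal factors of $\mathfrak r$. By rigidity its real form is semisimple without compact ideals. So it acts by zero on any finite-dimensional unitary module.

Let $M$ be the Harish-Chandra module of $\pi\in\Pi_u(\mathbf D)$. Let $I$ be the annihilator of an irreducible summand for the identity component whose associated variety contains $e$. By Theorem 2, $\mathfrak r_{nc}$ kills some irreducible $\mathcal W/I_\dagger$-module. Since $R$ normalizes $\mathfrak r_{nc}$, (W3) shows that it kills all of them. Being semisimple, it kills every finite-dimensional $\mathcal W/I_\dagger$-module. Hence $\mathfrak r_{nc}M_\dagger=0$.

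By Lemma 4.1, the image of $\mathcal W$ in $\mathrm{End}(M_\dagger)$ is generated by the definite factors of $\mathfrak r$, and these lie in $\mathfrak k_R$. The same holds for $M_\dagger\oplus M'_\dagger$, for any other $M'$ in $\Pi_u(\mathbf D)$. So (1) becomes
$$\mathrm{Hom}_{\mathfrak g,K}(M,M')=\mathrm{Hom}_{K_R}\big(\mathrm{Iso}_e(M),\mathrm{Iso}_e(M')\big).$$
Thus $\mathrm{Iso}_e(M)$ is irreducible and determines $M$.

On it, $\mathfrak k_R\cap\mathfrak r_{nc}$ acts by $\gamma_e$. So (P) holds by Lemma 2.1. After twisting by $\chi_0^{-1}$, the $GL$ factors act trivially. Each indefinite factor acts by a sign character, that is, by a character of $O(p_i,q_i)$. Lemma 4.2 gives the required form at the definite indices $i<\ell$. $\square$

### 4.3 Proof of Theorem 3

We first study $\overline{\mathcal W}=\mathcal W/\mathcal W\mathfrak r\mathcal W$. It is a tensor product over the simple ideals of $\mathfrak g$, so assume for the moment that $\mathfrak g$ is simple. For rigid $e$ one has $\mathfrak g_e=[\mathfrak g_e,\mathfrak g_e]+\mathbb Ce$ ([Ya], [dG]). In particular $\mathfrak r$ is semisimple.

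For $e\neq0$, the Casimir of $\mathfrak g$ gives a central element of $\mathcal W$. It is a nonzero multiple of $\Theta(e)$ plus a polynomial in generators of smaller weight.

We claim that $\overline{\mathcal W}$ is generated by the Casimir. Suppose $j>0$ and all generators of weight less than $j$ are polynomials in it. Take $x\in\mathfrak g_e(a)$ and $y\in\mathfrak g_e(b)$ with $a+b=j$. Then $\Theta x$ and $\Theta y$ commute in $\overline{\mathcal W}$, because either one of them lies in $\mathfrak r$ or both have weight less than $j$. By (W2), $\Theta[x,y]$ is a polynomial in the Casimir. This proves the claim by induction. If $\mathfrak g_e$ is perfect, the same induction shows $\dim\overline{\mathcal W}\le1$.

Since $\overline{\mathcal W}$ is commutative, the Poisson bracket vanishes at each point of its associated variety in the slice. The orbits of these points thus have dimension $\dim\mathcal O$. This variety is contracted to $e$, so each of its components lies in a sheet containing $e$. By rigidity the only such sheet is $\mathcal O$, which meets the slice only at $e$. Hence $\overline{\mathcal W}$ is finite-dimensional.

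Now let $\pi$ be as in Theorem 3 and $I=\mathrm{Ann}\,\pi$. By Theorem 2, some irreducible $\mathcal W/I_\dagger$-module is a $\overline{\mathcal W}$-module. By (W3) there are finitely many possible $I$, and hence finitely many $\pi$.

If $\mathfrak g_e$ is perfect, $\mathcal W$ has at most one irreducible module killed by $\mathfrak r$. The unipotent ideal comes from a quantization of $\mathbb C[\mathcal O]$, so it corresponds to a one-dimensional $\mathcal W$-module [LMM]. That module is killed by $\mathfrak r$, so the unipotent ideal equals $I$. $\square$

## Chapter 5. Construction, Unitarity and Infinitesimal Character

We return to the classical groups and assume (P). It remains to realize every $\sigma\in\Sigma(\mathbf D)$.

### 5.1 Known results

Let $\mathbf d$ be rigid. Let $\mathcal I(\mathbf d)$ be the infinitesimal character in Theorem 1(3) for trivial $\sigma$. It is attached to the orbit $\check{\mathcal O}$ of the Langlands or metaplectic dual with the following rows: $m_i-1$ for orthogonal $i$, $m_i+1$ for symplectic $i$, and one further row of length $1$ if $\ell$ is orthogonal and $m_\ell$ is even. These rows are distinct, so $\check{\mathcal O}$ is distinguished. Its dual orbit is $\mathcal O_{\mathbf d}$.

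**(U1)** [BMSZ, Thms. 2.1, 5.3(b)] The special unipotent representations attached to $\check{\mathcal O}$ are unitary. Taking associated cycles puts them in bijection with the admissible orbit data on $\mathcal O_{\mathbf d}$. In our terms, for each $\mathbf D$ and each sign character $\psi$, one of them lies in $\Pi_u(\mathbf D)$ and has isotropy representation $\chi_0\psi$.

**(U2)** These representations are *weakly unipotent*: tensoring with a finite-dimensional module produces no composition factor with shorter infinitesimal character. See [BV, Prop. 5.10] for the linear groups and [MY] for the metaplectic group.

**(U3)** ([V1, Thm. 7.1, Prop. 8.17], [KV, Ch. XII]) Let $Z$ be a unitary weakly unipotent module in the weakly fair range, and let $S=\dim\mathfrak u\cap\mathfrak k$. Then the cohomologically induced module $\mathcal L_j(Z)$ vanishes for $j\ne S$, and $\mathcal L_S(Z)$ is unitary.

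For $O(p,q)$, (U3) follows from the connected case, because $Z$ is a summand of a module induced from the identity component.

In (U3) the module $\mathcal L_S(Z)$ may be zero. We settle this by computing its isotropy representation.

### 5.2 One step

Let $\mathbf k$ assign to each definite index $i$ a highest weight $\mathbf k_i$ for $O(E_i)$, with nonnegative entries. Say that a nonzero representation $\tau$ of $K_R$ has *type* $\mathbf k$ if $\tau\otimes\chi_0^{-1}$ satisfies the following.

- It is trivial on the $GL$ factors and on the identity components of the indefinite factors.
- On each definite factor, all its highest weights equal $\mathbf k_i$ up to the sign of the last entry.

Call $\tau$ *complete* if its set of constituents is stable under twisting by sign characters. A complete representation of type $\mathbf k$ contains every irreducible representation of type $\mathbf k$.

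Consider a step at $i$, as in 2.2, and write $F=F_\Lambda$. Let $k\ge0$ be an integer and put
$$c=k+\tfrac12(r_i-s-1),\qquad\rho_F=\tfrac12(N-\dim F\mp1),$$
with the minus sign for orthogonal $\mathfrak g$. Thus $\rho(\mathfrak u)=\rho_F\,\mathrm{tr}_{F^*}$. By (P), $c-\rho_F$ is an integer for the linear groups and lies in $\frac12+\mathbb Z$ for $Mp_{2n}(\mathbb R)$.

So, for a Harish-Chandra module $X'$ of $G'$, we may form
$$Z=\det(F^*)^{c-\rho_F}\boxtimes X',\qquad\mathcal L_j(Z)=\Pi_j\Big(U(\mathfrak g)\otimes_{U(\mathfrak q)}\big(Z\otimes\textstyle\bigwedge^{\rm top}\mathfrak u\big)\Big),$$
where $\Pi_j$ is the derived Bernstein functor [KV]. Put $\mathcal L^c(X')=\sum_j(-1)^j\mathcal L_{S-j}(Z)$. The operation $\mathcal L^c$ adds to the infinitesimal character a segment of length $\dim F$ centered at $c$.

**Lemma 5.1.** *Let $X'$ be an integer combination of modules with associated variety in $\overline{K'e'}$. Suppose that $\mathrm{Iso}_{e'}(X')$ is a complete representation of type $\mathbf k'$. If $i=\ell$, suppose that $k$ is at least as large as every entry of $\mathbf k'_\ell$.*

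*Then $\mathcal L^c(X')$ is an integer combination of modules with associated variety in $\overline{Ke}$. Its isotropy representation is complete of type $\mathbf k$, where $\mathbf k_i=(k,\dots,k)$ if $i<\ell$, $\mathbf k_\ell=(k,\mathbf k'_\ell)$ if $i=\ell$, and the other weights are unchanged.*

*Proof.* We use the standard geometric form of Blattner's formula; compare [T] for the resulting associated varieties. First let $X'$ be a module, with a good filtration. The generalized Verma module above has a filtration by $U(\mathfrak k)$-submodules whose associated graded is
$$U(\mathfrak k)\otimes_{U(\mathfrak q\cap\mathfrak k)}\Big(S(\mathfrak p)\otimes_{S(\mathfrak q\cap\mathfrak p)}\mathrm{gr}\,Z\otimes\textstyle\bigwedge^{\rm top}\mathfrak u\Big).$$
Applying $\Pi_{S-j}$ to this module gives $R^j\mu_*\mathcal F$. Here $\mathcal F$ is the equivariant sheaf, supported on $\mathcal Z$, defined by $\mathrm{gr}\,Z\otimes\bigwedge^{\rm top}(\mathfrak u\cap\mathfrak p)$. We obtain a spectral sequence of finitely generated $(S(\mathfrak p),K)$-modules from the $R^j\mu_*\mathcal F$ to the $\mathrm{gr}\,\mathcal L_{S-j}(Z)$. By Lemma 2.2, all are supported on $\overline{Ke}$.

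The set $\mu^{-1}(Ke)$ lies over $K'e'$, so it is smooth. It is therefore the homogeneous bundle over $Ke$ with fiber $Y$. By additivity, for general $X'$ as in the lemma,
$$\mathrm{Iso}_e(\mathcal L^cX')=\sum_j(-1)^jH^j(Y,\mathcal E),$$
where $\mathcal E$ is the homogeneous bundle defined by the $D$-module
$$\tau'\otimes\det(F^*)^{c-\rho_F}\otimes\textstyle\bigwedge^{\rm top}(\mathfrak u\cap\mathfrak p),\qquad\tau'=\mathrm{Iso}_{e'}(X').\tag{8}$$

Compute the canonical bundle of $\mathcal Z$ at $(F,e)$ from its two fibrations, over $Ke$ and over $K/Q_K$. On the Lie algebra of $D$ this gives
$$2\gamma_e-(r_i-s-1)\,\mathrm{tr}_{\Lambda^*}=2\gamma_{e'}+2\rho(\mathfrak u\cap\mathfrak p)-2\rho(\mathfrak u\cap\mathfrak k).$$
The second term on the left is the canonical bundle of $Y$. Also $\mathrm{tr}_{F^*}=\mathrm{tr}_{\Lambda^*}$ there, since $\mathfrak r$ acts on $E_{>i}$ with trace zero. So the differential of (8) is
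$$(d\tau'-\gamma_{e'})+k\,\mathrm{tr}_{\Lambda^*}+\gamma_e .$$

By the hypothesis on $k$, every constituent of (8) is dominant. The Borel–Weil–Bott theorem shows that the higher cohomology vanishes and that $H^0(Y,\mathcal E)$ is nonzero of type $\mathbf k$.

Finally, the restriction to $D$ of a sign character of $K_R$ is the pullback of a sign character of $K'_R$. So completeness passes from $\tau'$ to (8), and then to $H^0(Y,\mathcal E)$. $\square$

### 5.3 Proof of Theorem 1

Let $\sigma\in\Sigma(\mathbf D)$, with highest weights $\mathbf k$. We list the following steps.

- For each definite $i<\ell$, take one step at $i$, with $k=k_i$ and $c=k_i+\frac14(r_i-2)$.
- If $\ell$ is definite with $\mathbf k_\ell=(a_1,a_2,\dots)$, take $\lfloor r_\ell/2\rfloor$ steps at the last index. The $j$-th has $k=a_j$ and $c=a_j+\frac{r_\ell}2-j$.

All these values of $c$ are nonnegative. Starting from $(E,e)$, perform the steps in order of decreasing $c$. This is possible for two reasons. A step leaves the other orthogonal factors unchanged, apart from renumbering. And the steps at the last index have strictly decreasing $c$, so they occur in their natural order.

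We arrive at a group $G'$ and a rigid orbit $K'e'$ satisfying (P), in which every definite index has $r_i=1$. The successive spaces $F$ form a flag. Its stabilizer is a $\theta$-stable parabolic subalgebra with Levi subgroup $\prod U(a,b)\times G'$, up to the metaplectic cover.

Let $X'$ be the direct sum of the special unipotent representations given by (U1) for $K'e'$. If $\dim E'\le1$, take the sum of the characters of $G'$. Then $\mathrm{Iso}_{e'}(X')$ is complete.

Apply the operations $\mathcal L^c$ to $X'$, in the order opposite to that of the steps. By Lemma 5.1, the resulting virtual module $X$ is supported on $\overline{Ke}$, and $\mathrm{Iso}_e(X)$ is complete of type $\mathbf k$. In particular it contains $\chi_0\otimes\sigma$.

By induction in stages, $X$ is the Euler characteristic of a single cohomological induction, from a unitary character tensored with $X'$. The inequalities $c_1\ge c_2\ge\dots\ge0$ say exactly that this induction is weakly fair. By (U2) and (U3), $X$ is the class of a unitary module.

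Some irreducible summand $\pi$ of this module has $\chi_0\otimes\sigma$ in its isotropy representation. Then $\pi\in\Pi_u(\mathbf D)$, and Theorem 4.3 forces $\mathrm{Iso}_e(\pi)=\chi_0\otimes\sigma$. Together with Theorem 4.3, this proves the statement about (P) and parts 1 and 2.

The infinitesimal character of $\pi$ consists of $\mathcal I(\mathbf d')$ and one segment for each step. A step at $i<\ell$ gives a segment of length $\frac12(m_i+m_{i+1})$ centered at $c$, which runs from $k_i+\frac{m_i}2-1$ to $k_i-\frac{m_{i+1}}2$. The steps at the last index give $\mathbf k_\ell+\rho(\mathfrak o(m_\ell))$. This proves part 3. $\square$

*Proof of the Corollary.* By rigidity, a definite index with $r_i>1$ has $r_i\ge3$, and then $\Sigma(\mathbf D)$ is infinite. If there is no such index, $\Sigma(\mathbf D)$ is the finite set of sign characters. All of these are accounted for by (U1). $\square$

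## Chapter 6. Perspectives

Two cases of the rigid problem are not settled here. For groups other than those of Theorem 1, we have not classified the representations when $\mathfrak r_0$ has a compact ideal. For the six exceptional orbits with $\mathfrak g_e\ne[\mathfrak g_e,\mathfrak g_e]$, Theorem 3 gives finiteness but does not decide which annihilators occur.

Theorem 2 holds for every orbit. For the groups and orbits of Theorem 1, every isotropy representation that survives the resulting restrictions is realized by a unitary representation. It would be interesting to know for which other orbits positivity on the W-algebra is sufficient for unitarity.

## References

[AIMV] J. Adams, A. Ionov, L. Mason-Brown, D. Vogan, *The unitarity of Arthur packets for real reductive groups*, arXiv:2606.01609.

[B] D. Barbasch, *The unitary dual for complex classical Lie groups*, Invent. Math. 96 (1989).

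[BMSZ] D. Barbasch, J.-J. Ma, B. Sun, C.-B. Zhu, *Special unipotent representations of real classical groups: construction and unitarity*, arXiv:1712.05552.

[BV] D. Barbasch, D. Vogan, *Unipotent representations of complex semisimple groups*, Ann. of Math. 121 (1985).

[Br] M. Brion, *Sur l'image de l'application moment*, Lecture Notes in Math. 1296 (1987).

[BK] J. Brundan, A. Kleshchev, *Shifted Yangians and finite W-algebras*, Adv. Math. 200 (2006).

[CM] D. Collingwood, W. McGovern, *Nilpotent Orbits in Semisimple Lie Algebras*, Van Nostrand Reinhold, 1993.

[CF] A. Córdoba, C. Fefferman, *Wave packets and Fourier integral operators*, Comm. Partial Differential Equations 3 (1978).

[DM] D. Davis, L. Mason-Brown, *Hodge theory, intertwining functors, and the Orbit Method for real reductive groups*, arXiv:2503.14794.

[EHW] T. Enright, R. Howe, N. Wallach, *A classification of unitary highest weight modules*, Progr. Math. 40 (1983).

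[GG] W. L. Gan, V. Ginzburg, *Quantization of Slodowy slices*, Int. Math. Res. Not. (2002).

[GGS] R. Gomez, D. Gourevitch, S. Sahi, *Whittaker supports for representations of reductive groups*, Ann. Inst. Fourier 71 (2021).

[dG] W. de Graaf, *Computations with nilpotent orbits in SLA*, arXiv:1301.1149.

[He] H. He, *Unipotent representations and quantum induction*, arXiv:math/0210372.

[HL] J.-S. Huang, J.-S. Li, *Unipotent representations attached to spherical nilpotent orbits*, Amer. J. Math. 121 (1999).

[KV] A. Knapp, D. Vogan, *Cohomological Induction and Unitary Representations*, Princeton, 1995.

[KR] B. Kostant, S. Rallis, *Orbits and representations associated with symmetric spaces*, Amer. J. Math. 93 (1971).

[Li] J.-S. Li, *On the classification of irreducible low rank unitary representations of classical groups*, Compositio Math. 71 (1989).

[L1] I. Losev, *Quantized symplectic actions and W-algebras*, J. Amer. Math. Soc. 23 (2010).

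[L2] I. Losev, *Finite-dimensional representations of W-algebras*, Duke Math. J. 159 (2011).

[L3] I. Losev, *Dimensions of irreducible modules over W-algebras and Goldie ranks*, Invent. Math. 200 (2015).

[LMM] I. Losev, L. Mason-Brown, D. Matvieievskyi, *Unipotent ideals and Harish-Chandra bimodules*, arXiv:2108.03453.

[LY] I. Losev, S. Yu, *On Harish-Chandra modules over quantizations of nilpotent orbits*, arXiv:2309.11191.

[MY] J.-J. Ma, S. Yu, *Weak unipotence and Langlands duality*, arXiv:2510.13523.

[M] C. Mœglin, *Front d'onde des représentations des groupes classiques p-adiques*, Amer. J. Math. 118 (1996).

[NV] P. Nelson, A. Venkatesh, *The orbit method and analysis of automorphic forms*, Acta Math. 226 (2021).

[N] L. Ness, *A stratification of the null cone via the moment map*, with an appendix by D. Mumford, Amer. J. Math. 106 (1984).

[P] A. Premet, *Special transverse slices and their enveloping algebras*, Adv. Math. 170 (2002).

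[PT] A. Premet, L. Topley, *Derived subalgebras of centralisers and finite W-algebras*, Compositio Math. 150 (2014).

[S] J. Sekiguchi, *Remarks on real nilpotent orbits of a symmetric pair*, J. Math. Soc. Japan 39 (1987).

[T] P. Trapa, *Richardson orbits for real classical groups*, J. Algebra 286 (2005).

[V1] D. Vogan, *Unitarizability of certain series of representations*, Ann. of Math. 120 (1984).

[V2] D. Vogan, *Associated varieties and unipotent representations*, Progr. Math. 101 (1991).

[Ya] O. Yakimova, *On the derived algebra of a centraliser*, Bull. Sci. Math. 134 (2010).

[Yu] S. Yu, *Special unipotent representations and the coadjoint orbit method*, arXiv:2607.20144.
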